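\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=30mm,top=25mm,right=30mm,bottom=30mm]{geometry}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{definition*}{Definition}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Rst}{\mathrm{Rst}}
\newcommand{\Stab}{\mathrm{Stab}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Lv}{\mathcal{L}}
\newcommand{\Or}{\mathcal{O}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{Invariant random subgroups and characters\\ of branch groups}
\author{Claude}
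\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the ergodic invariant random subgroups and the indecomposable characters of a class of branch groups that we call tame. It contains the finitary branch groups, those of bounded activity, and the self-replicating ones defined by finite automata. For an arbitrary countable weakly branch group we prove that every indecomposable character is induced from the pointwise stabilizer of a random closed subset of the boundary. This extends to characters a theorem of Bencs and T\'oth and of Zheng.

As an application, the Grigorchuk group is Hilbert--Schmidt stable, and the Basilica group is both permutation stable and Hilbert--Schmidt stable. Tameness cannot be dropped: we construct a finitely generated amenable just-infinite branch group with an IRS that is not co-sofic.
\end{abstract}

\section{Introduction}\label{section:intro}

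An \emph{invariant random subgroup} (IRS) of a countable group $\Gamma$ is a random subgroup whose law is unchanged by conjugation \cite{AGV}. A \emph{character} of $\Gamma$ is a positive definite class function $\chi$ with $\chi(1)=1$. It is \emph{indecomposable} if it is an extreme point of the set of characters. Every IRS $H$ gives a character $g\mapsto\P[g\in H]$, but a character need not be of this form.

Complete lists of these objects are known for several groups that are simple or nearly so. Examples include the finitary symmetric group \cite{Thoma,Vershik} and full groups of Cantor minimal systems \cite{Zheng,DM}. In this paper we give such lists for branch groups, where a containment theorem was known. To state it we need some notation; the remaining definitions are in Section \ref{section:preliminaries}.

Let $\Gamma$ be a countable weakly branch group acting on a rooted tree $T$. For $U\subseteq\partial T$ let $\Rst(U)$ consist of the elements of $\Gamma$ that fix every point outside $U$. Let $N_m$ be the derived subgroup of the rigid stabilizer of the $m^{\mathrm{th}}$ level, and put $N_m(U)=N_m\cap\Rst(U)$. For a closed set $C\subseteq\partial T$ let $U_n(C)$ be the union of the level $n$ cylinders that miss $C$. Given integers $m_n\geq n$, set
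\[L'\big(C,(m_n)\big)=\big\langle N_{m_n}(U_n(C))\ \big|\ n\geq0\big\rangle.\]
Finally let $\widetilde C$ be the translate of $C$ by a Haar random element of the closure $\overline\Gamma\leq\Aut(T)$.

The main theorem of Bencs and T\'oth \cite[Theorem 5]{BT} concerns an ergodic IRS $H$ of a finitary regular branch group. It says that $\Fix(H)$ has the law of some $\widetilde C$, and that for some sequence $(m_n)$
\begin{equation}\label{eqn:containment}
H\geq L'\big(\Fix(H),(m_n)\big)\quad\text{almost surely.}
\end{equation}
Zheng \cite[Corollary 1.5]{Zheng} proved (\ref{eqn:containment}) for the ergodic IRS's of all countable weakly branch groups. She also raised the question of a complete classification in specific cases such as the first Grigorchuk group $\mathfrak G$. The answer depends on the following property.

\begin{definition*}
The group $\Gamma$ is \emph{tame} if for every closed $C\subseteq\partial T$, almost surely every element of $\Gamma$ that fixes $\widetilde C$ pointwise fixes a neighborhood of $\widetilde C$ pointwise.
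\end{definition*}

Finitary groups are tame. By Proposition \ref{proposition:tame} so are the groups of bounded activity, such as $\mathfrak G$, the Gupta--Sidki groups and the Basilica group, and all self-replicating branch groups of finite-state automorphisms.

For a subgroup $H\leq\Gamma$ put $H_n=H\cap\Rst\big(U_n(\Fix(H))\big)$. We call $H$ \emph{admissible} if
\begin{enumerate}[({A}1)]
\item $H=\bigcup_nH_n$;
\item each $H_n$ contains $N_m\big(U_n(\Fix(H))\big)$ for some $m$;
\item each $H_n$ has finitely many conjugates in $\Gamma$.
\end{enumerate}
By (A3), the subgroups $H_n$ can be conjugated by elements of the profinite completion $\widehat\Gamma$.

\begin{theorem}\label{theorem:irs}
Let $\Gamma$ be a countable branch group.
\begin{enumerate}[(i)]
\item If $H$ is admissible and $\gamma\in\widehat\Gamma$ is Haar random, then $\widetilde H=\bigcup_n\gamma H_n\gamma^{-1}$ is an ergodic IRS. Two admissible subgroups $H$ and $K$ give the same IRS if and only if $H_n$ is conjugate to $K_n$ for every $n$.
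\item Every ergodic IRS of $\Gamma$ is of this form if and only if $\Gamma$ is tame.
\end{enumerate}
\end{theorem}

For just-infinite groups, such as $\mathfrak G$, the parameters are especially simple. An admissible subgroup amounts to a closed set $C$ and finite index subgroups $H_n\leq\Rst(U_n(C))$ with $H_{n+1}\cap\Rst(U_n(C))=H_n$.

We turn to characters. Dudko and Grigorchuk \cite{DG} used the random sets $\widetilde C$ to construct continuum many indecomposable characters. The next theorem shows that such a set lies behind every indecomposable character. It is the counterpart of (\ref{eqn:containment}), and it does not require tameness. Characters of subgroups are always extended to $\Gamma$ by zero, and $\Stab(K)$ is the pointwise stabilizer of $K$.

\begin{theorem}\label{theorem:induced}
Let $\chi$ be an indecomposable character of a countable weakly branch group $\Gamma$. There are a closed set $C\subseteq\partial T$, a sequence $(m_n)$ and a measurable $\Gamma$-equivariant family of characters $\chi_K$ of $\Stab(K)$, defined for almost every translate $K$ of $C$, such that
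\[\chi=\E\big[\chi_{\widetilde C}\big]\qquad\text{and}\qquad\chi_{\widetilde C}=1\text{ on }L'\big(\widetilde C,(m_n)\big)\text{ almost surely.}\]
The law of the pair $(\widetilde C,\chi_{\widetilde C})$ is determined by $\chi$.
\end{theorem}

For tame branch groups this leads to a full list. A \emph{tower} consists of a closed set $C$ and irreducible finite dimensional unitary representations $\rho_n$ of $\Rst(U_n(C))$, such that $\rho_n$ occurs in the restriction of $\rho_{n+1}$. Let $\varphi_\rho$ denote the normalized character of $\rho$. In a branch group the pair $(U_n(C),\rho_n)$ has a finite $\Gamma$-orbit $\Or_n$, where equivalent representations are identified. We put
\[\chi_n=\frac1{|\Or_n|}\sum_{(U,\rho)\in\Or_n}\varphi_\rho.\]

\begin{theorem}\label{theorem:characters}
Let $\Gamma$ be a countable tame branch group. For every tower the functions $\chi_n$ converge pointwise to an indecomposable character, and every indecomposable character arises in this way. Two towers give the same character if and only if they have the same orbits $\Or_n$ for all $n$.
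\end{theorem}

An IRS is \emph{co-sofic} if it is a weak limit of IRS's supported on finite index subgroups. For amenable groups, co-soficity governs permutation stability \cite{BLT}, and approximation of characters governs Hilbert--Schmidt stability \cite{HS}. Zheng \cite[Theorems 1.7 and 6.6]{Zheng} proved that all IRS's are co-sofic in just-infinite branch groups satisfying a contraction and a bounded activity assumption. In particular $\mathfrak G$ is permutation stable. We need neither contraction nor just-infiniteness, and we treat characters as well.

\begin{theorem}\label{theorem:stability}
Let $\Gamma$ be a countable tame weakly branch group such that every $\Gamma/N_m$ is finitely generated and virtually nilpotent. Then every IRS of $\Gamma$ is co-sofic, and every character is a pointwise limit of normalized characters of finite dimensional representations.

In particular, the Basilica group and all finitely generated amenable tame branch groups are permutation stable and Hilbert--Schmidt stable.
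\end{theorem}

To our knowledge, Hilbert--Schmidt stability of $\mathfrak G$ and both stability properties of the Basilica group are new.

One would like to have Theorems \ref{theorem:irs}--\ref{theorem:stability} for all branch groups. The classification and the stability statements both fail in that generality. Write $\Alt(T)$ for the group of automorphisms all of whose vertex permutations are even, and $\Alt_f(T)$ for its finitary subgroup.

\begin{theorem}\label{theorem:counterexample}
On the $5$-ary tree there is a finitely generated amenable just-infinite branch group $\Alt_f(T)\leq\Gamma\leq\Alt(T)$ that is not tame and has an ergodic IRS $H$ with the following property. The character $g\mapsto\P[g\in H]$ is not a limit of normalized characters of finite dimensional representations. Hence $H$ is not co-sofic, and $\Gamma$ is neither permutation stable nor Hilbert--Schmidt stable.
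\end{theorem}

Unstable residually finite amenable groups were found earlier among solvable groups \cite{BLT,Eckhardt}. The generators in Theorem \ref{theorem:counterexample} are not all finite-state, and we leave the following open.

\begin{problem}
Is every weakly branch group of finite-state automorphisms tame?
\end{problem}

\begin{remark}
Theorem \ref{theorem:irs} builds on Zheng's theorem (\ref{eqn:containment}) and on an argument from \cite{BT}. The results on characters do not use (\ref{eqn:containment}). Projections onto the vectors fixed by rigid stabilizers are a tool of Dudko and Medynets in the character theory of full groups, see \cite{DM}. Our main step is Proposition \ref{proposition:vanishing}, which combines such projections with the type decomposition of finite von Neumann algebras.
\end{remark}

Section \ref{section:preliminaries} fixes notation and collects the facts we use. In Section \ref{section:germs} we give criteria for tameness, and in Section \ref{section:irs} we prove Theorem \ref{theorem:irs}. Theorems \ref{theorem:induced} and \ref{theorem:characters} are proved in Section \ref{section:characters}, and Theorem \ref{theorem:stability} in Section \ref{section:corollaries}. Section \ref{section:example} constructs the group of Theorem \ref{theorem:counterexample}. Its amenability is checked in the Appendix.

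\section{Preliminaries}\label{section:preliminaries}

\subsection{Automorphisms of rooted trees}

Let $T$ be an infinite, locally finite, spherically homogeneous rooted tree. Its vertices are finite words, $\Lv_n$ is the set of words of length $n$, and $\partial T$ is the compact space of infinite words, or rays. The \emph{shadow} $\Sh(v)$ is the cylinder of rays that begin with $v$. The prefix of length $n$ of a ray $x$ is written $x|_n$.

Automorphisms act on the left. The \emph{section} $g|_v$ is defined by $g(vw)=g(v)\,g|_v(w)$. An automorphism has \emph{bounded activity} if the number of vertices of $\Lv_n$ where its section is nontrivial is bounded in $n$. These automorphisms form a group, which contains the finitary ones. An automorphism of the $d$-ary tree is \emph{finite-state} if it has finitely many distinct sections. A group $\Gamma$ acting on the $d$-ary tree is \emph{self-replicating} if $\{g|_v\mid g\in\Gamma,\ gv=v\}=\Gamma$ for all $v\in\Lv_1$.

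Throughout, $\Gamma\leq\Aut(T)$ is countable and transitive on every level. So $\overline\Gamma$ is transitive on $\partial T$.

\subsection{Closed subsets of the boundary}

An \emph{$n$-set} is a union of shadows of vertices in $\Lv_n$. A sequence of $n$-sets $U_n$ is \emph{consistent} if each $U_n$ is the largest $n$-set contained in $U_{n+1}$. By compactness, $C\mapsto(U_n(C))_n$ is a bijection from closed sets, including $\emptyset$, to consistent sequences. This gives the Borel structure on closed sets. The map $H\mapsto\Fix(H)$ is Borel, because $\Fix(H)$ misses $\Sh(v)$ exactly when some finite subset of $H$ has no common fixed point there.

The elements that fix a neighborhood of $C$ pointwise form the group
\[\Stab^0(C)=\bigcup_n\Rst(U_n(C))\leq\Stab(C).\]
As $\Gamma$ and $\overline\Gamma$ induce the same group on each level, every $\Gamma$-invariant random closed set $K$ is $\overline\Gamma$-invariant, see \cite[Section 2.5]{BT}. So $K$ has the law of its own translate by an independent Haar random element. By Fubini's theorem,
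\begin{equation}\label{eqn:tame}
\text{if $\Gamma$ is tame, then }\Stab(K)=\Stab^0(K)\text{ almost surely.}
\end{equation}

\subsection{Branch groups}

Write $\Rst(v)=\Rst(\Sh(v))$ and $\Rst(\Lv_n)=\prod_{v\in\Lv_n}\Rst(v)$. The group $\Gamma$ is \emph{weakly branch} if every $\Rst(v)$ is nontrivial, and \emph{branch} if every $\Rst(\Lv_n)$ has finite index. It is \emph{just-infinite} if all its proper quotients are finite. Every nontrivial normal subgroup contains some $N_m$ \cite[proof of Theorem 4]{Grigorchuk}.

If $U$ is an $n$-set and $m\geq n$, then $N_m(U)$ is the product of the derived subgroups $\Rst(w)'$ over the $w\in\Lv_m$ with $\Sh(w)\subseteq U$. These groups decrease with $m$. We abbreviate $N_m(\Sh(v))$ to $N_m(v)$.

\begin{lemma}\label{lemma:orbits}
If $\Gamma$ is weakly branch, then all orbits of $\Rst(v)'$ on $\Sh(v)$ are infinite.
\end{lemma}

\begin{proof}
Take $g\in\Rst(v)$ moving a vertex $w$, and $1\neq h\in\Rst(w)$. Then $g$ and $h$ do not commute, so $\Rst(v)'\neq1$. The stabilizer of $v$ normalizes $\Rst(v)'$ and has dense orbits in $\Sh(v)$. Hence $\Rst(v)'$ has no fixed point in $\Sh(v)$.

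Suppose some $x\in\Sh(v)$ has a finite orbit. Choose $w$ below $v$ such that $\Sh(w)$ meets this orbit only in $x$. Then $\Rst(w)'$ fixes $x$, a contradiction.
\end{proof}

The counting in the next proof is Ab\'ert's argument for the nonlinearity of weakly branch groups \cite{Abert}.

\begin{lemma}\label{lemma:finite_dim}
Let $\Gamma$ be weakly branch. For every vertex $v$ and every $k$ there is an $m$ such that all $k$-dimensional representations of $\Rst(v)$ are trivial on $N_m(v)$.
\end{lemma}

\begin{proof}
By Lemma \ref{lemma:orbits} and compactness, there is an $m$ such that every $w\in\Lv_m$ below $v$ has more than $k^2$ images under $\Rst(v)$. Let $\rho$ be $k$-dimensional, and suppose that $\rho(\Rst(w))$ is not abelian for such a $w$. Then the same holds for all vertices $w_1,\dots,w_r$ in the orbit of $w$.

Choose noncommuting matrices $a_i,b_i\in\rho(\Rst(w_i))$. As $b_j$ commutes with $a_i$ for all $i\neq j$ but not with $a_j$, the $a_i$ are linearly independent. This contradicts $r>k^2$.
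\end{proof}

\subsection{Characters and stability}

The GNS construction attaches to a character $\chi$ a unitary representation $\pi$, the von Neumann algebra $M=\pi(\Gamma)''$, and a faithful normal trace $\tau$ on $M$ with $\tau\circ\pi=\chi$. The character is indecomposable exactly when $M$ is a factor.

We use the following facts from \cite[Section V.1]{Takesaki}. A finite von Neumann algebra is the direct sum of a type $\mathrm{II}_1$ algebra and of algebras $M_k(\mathbb C)\otimes Z_k$ with $Z_k$ abelian. For every $r$, the identity of a type $\mathrm{II}_1$ algebra is a sum of $r$ equivalent orthogonal projections.

A group is \emph{permutation stable} if every asymptotic homomorphism to finite symmetric groups, in the normalized Hamming metric, is pointwise asymptotic to a sequence of homomorphisms. \emph{Hilbert--Schmidt stability} is the same property for unitary groups with the normalized Hilbert--Schmidt metric. We need three known results.
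\begin{enumerate}[({S}1)]
\item A finitely generated amenable group is permutation stable if and only if all its IRS's are co-sofic \cite[Theorem 1.3]{BLT}.
\item An amenable group is Hilbert--Schmidt stable if and only if all its characters are pointwise limits of normalized characters of finite dimensional unitary representations \cite[Theorem 4]{HS}.
\item Finitely generated virtually nilpotent groups are permutation stable \cite[Theorem 1.2]{BLT} and Hilbert--Schmidt stable \cite{LV}.
\end{enumerate}

\section{Fixed points and germs}\label{section:germs}

Let $\partial\Fix(g)$ be the topological boundary of $\Fix(g)$. It consists of the fixed points at which the germ of $g$ is nontrivial. Tameness says that for all $g$ and $C$ the event
\[\widetilde C\subseteq\Fix(g)\quad\text{and}\quad\widetilde C\cap\partial\Fix(g)\neq\emptyset\]
has probability zero. All sections of $g$ along a ray of $\partial\Fix(g)$ are nontrivial. So this set is finite when $g$ has bounded activity.

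\begin{proposition}\label{proposition:tame}
The group $\Gamma$ is tame in each of the following cases:
\begin{enumerate}[(i)]
\item $\partial\Fix(g)$ is countable for every $g\in\Gamma$;
\item $\Gamma$ is a self-replicating branch group of finite-state automorphisms.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Let $x\in\partial\Fix(g)$, and choose points $x_j\notin\Fix(g)$ tending to $x$. By transitivity $\P[x\in\widetilde C]=\P[x_j\in\widetilde C]$. Therefore
\[\P\big[x\in\widetilde C\subseteq\Fix(g)\big]\leq\P\big[x\in\widetilde C,\ x_j\notin\widetilde C\big]=\P\big[x\notin\widetilde C,\ x_j\in\widetilde C\big].\]
The right hand side tends to $0$ because $\widetilde C$ is closed. Now sum over $x$.

(ii) Let $S_n$ be the pointwise stabilizer of $\Lv_n$ in $\overline\Gamma$. For $v\in\Lv_1$ the sections at $v$ of the elements of $\Rst(v)$ form a finite index subgroup of $\Gamma$. Its closure is open in $\overline\Gamma$. So there is a $D$ such that $\overline\Gamma$ contains the copy of $S_D$ acting below any one vertex of $\Lv_1$. These copies lie in $S_D$, so by induction $\overline\Gamma$ contains the copy of $S_D$ below every vertex.

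The orbits of $S_D$ on $\partial T$ are closed and finite in number, so they are $s$-sets for some $s$. It follows that for all $x$ and $n$
\[\Sh(x|_{n+s})\subseteq S_nx\subseteq\Sh(x|_n).\]
Hence, for a Haar random $k\in S_n$, the point $kx$ is uniformly distributed on the clopen set $S_nx$.

Fix $g$, and choose $r$ such that every nontrivial section of $g$ moves a vertex of $\Lv_r$. If $x\in\partial\Fix(g)$, then $g$ moves a vertex of $\Lv_{n+s+r}$ below $x|_{n+s}$. Thus $kx\notin\Fix(g)$ with probability at least $d^{-s-r}$.

Let $A=\{\gamma\in\overline\Gamma\mid\gamma C\subseteq\Fix(g)\}$. We have shown that if $\gamma C$ meets $\partial\Fix(g)$, then $A$ has relative measure at most $1-d^{-s-r}$ in the coset $S_n\gamma$, for every $n$. By martingale convergence this relative measure tends to $1$ for almost every $\gamma\in A$. So $\gamma C$ misses $\partial\Fix(g)$ for almost every $\gamma\in A$.
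\end{proof}

\section{IRS's in branch groups}\label{section:irs}

\begin{proof}[Proof of Theorem \ref{theorem:irs}]
(i) Let $H$ be admissible, $C=\Fix(H)$ and $U_n=U_n(C)$. By (A2) and Lemma \ref{lemma:orbits} we have $\Fix(H_n)=\partial T\setminus U_n$. So $H_{n+1}$ determines $U_{n+1}$, hence $U_n$, hence $H_n=H_{n+1}\cap\Rst(U_n)$. This gives an equivariant map from the finite conjugacy class of $H_{n+1}$ onto that of $H_n$. Let $\Omega$ be the inverse limit of these classes. By compactness $\widehat\Gamma$ acts transitively on $\Omega$.

For $\gamma\in\widehat\Gamma$ put $K=\bigcup_n\gamma H_n\gamma^{-1}$, an increasing union. Then
\[\Fix(K)=\bigcap_n(\partial T\setminus\gamma U_n)=\gamma C.\]
For $j\geq n$ we have $\gamma H_j\gamma^{-1}\cap\Rst(\gamma U_n)=\gamma H_n\gamma^{-1}$, so $K_n=\gamma H_n\gamma^{-1}$. Thus taking unions is an equivariant Borel bijection from $\Omega$ onto the set
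\[[H]=\{K\text{ admissible}\mid K_n\text{ is conjugate to }H_n\text{ for all }n\},\]
with inverse $K\mapsto(K_n)_n$.

An inverse limit of finite transitive $\Gamma$-sets carries exactly one invariant probability measure. So $\widetilde H$ is the only IRS concentrated on $[H]$, and in particular it is ergodic. Two sets $[H]$ and $[K]$ are equal or disjoint, which proves (i).

(ii) Let $\Gamma$ be tame and let $H$ be an ergodic IRS. Almost surely (A1) holds by (\ref{eqn:tame}), and (A2) holds by (\ref{eqn:containment}) with the deterministic value $m=m_n$.

For (A3) we follow the proof of \cite[Theorem 6]{BT}. Both $H_n$ and $J=H_n\cap\Rst(\Lv_m)$ are equivariant functions of $H$, so they are ergodic IRS's. The group $J$ lies between the product of the $\Rst(w)$ with $w\in\Lv_m$, $\Sh(w)\subseteq U_n(\Fix(H))$, and the derived subgroup of that product. So $J$ is normalized by $\Rst(\Lv_m)$, which has finite index. By ergodicity $J$ takes only finitely many values.

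As $H_n$ is generated by $J$ and finitely many further elements, it takes countably many values. An ergodic probability measure on a countable set lives on one finite orbit. Hence $H$ is concentrated on $[K]$ for a single admissible $K$, and by the proof of (i) it has the law of $\widetilde K$.

Conversely, suppose that every ergodic IRS is almost surely admissible. For a closed set $C$, the group $\Stab(\widetilde C)$ is an ergodic IRS, and its fixed point set is $\widetilde C$ by Lemma \ref{lemma:orbits}. Now (A1) says that $\Stab(\widetilde C)=\Stab^0(\widetilde C)$ almost surely.
\end{proof}

\begin{remark}
We justify the description given for just-infinite $\Gamma$. Here $N_m$ has finite index, so (A2) implies that $H_n$ has finite index in $\Rst(U_n)$. Conversely, a finite index subgroup of $\Rst(U_n)$ contains some $N_m(U_n)$, by Lemma \ref{lemma:finite_dim} applied to the permutation representation on its cosets. It is then normalized by $N_m$, and its fixed point set is $\partial T\setminus U_n$.
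\end{remark}

\section{Characters of weakly branch groups}\label{section:characters}

In this section $\Gamma$ is weakly branch, $\chi$ is a character, and $(\pi,M,\tau)$ is its GNS triple.

\subsection{The random closed set of a character}

For $v\in\Lv_n$ and $m\geq n$ let $p_{v,m}$ be the projection onto the vectors fixed by $N_m(v)$. As $N_m(v)$ is normal in $\Rst(v)$, this projection lies in the center of $\pi(\Rst(v))''$. It increases with $m$, and we put
\[e_v=\lim_{m\to\infty}p_{v,m}.\]
The projections $e_v$ of a given level commute, because their rigid stabilizers do. Also $e_v$ is the product of the $e_w$ over the children $w$ of $v$, because the same holds for $p_{v,m}$ when $m>n$. So all the $e_v$ commute. For an $n$-set $U$ define
\[q_{n,U}=\prod_{v\in\Lv_n,\ \Sh(v)\subseteq U}e_v\prod_{v\in\Lv_n,\ \Sh(v)\not\subseteq U}(1-e_v).\]

For fixed $n$ these projections are orthogonal and sum to $1$. We have $q_{n+1,V}\leq q_{n,U}$ when $U$ is the largest $n$-set inside $V$. Moreover
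\[\pi(g)\,q_{n,U}\,\pi(g)^*=q_{n,gU}.\]
In particular $q_{n,U}$ commutes with $\pi(\Rst(U))$ and with $\pi(\Rst(\Lv_n))$. By Kolmogorov's extension theorem there is an invariant random closed set $K_\chi$ with
\[\P\big[U_n(K_\chi)=U\big]=\tau(q_{n,U}).\]
One should think of $e_v$ as the event that $K_\chi$ misses $\Sh(v)$. The next proposition says that an element contributes to $\chi$ only where it fixes $K_\chi$.

\begin{proposition}\label{proposition:vanishing}
If $gv\neq v$ and $y\in M$ commutes with $\pi(\Rst(v))$, then
\[\tau\big(\pi(g)(1-e_v)y\big)=0.\]
\end{proposition}

\begin{proof}
Let $P=\pi(\Rst(v))''$, and let $z$ be the identity of its summand $M_k(\mathbb C)\otimes Z_k$. The $k$-dimensional representations of this summand separate its points. By Lemma \ref{lemma:finite_dim} there is an $m$ with $\pi(h)z=z$ for all $h\in N_m(v)$. So $z\leq p_{v,m}\leq e_v$. This holds for all $k$, so $P(1-e_v)$ is zero or of type $\mathrm{II}_1$.

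Given $r$, write $1-e_v=f_1+\dots+f_r$ with orthogonal projections $f_j$ that are equivalent in $P$. Put $u=\pi(g)$ and $f_j'=uf_ju^*$. The $f'_j$ are orthogonal projections in $\pi(\Rst(gv))''$, so they commute with $P$. In particular $f_jf_j'$ is a projection. Since $f_j$ commutes with $y$,
\[\big|\tau(uf_jy)\big|=\big|\tau(f_juf_jy)\big|=\big|\tau(f_jf_j'uy)\big|\leq\|y\|\,\tau(f_jf'_j).\]
Choose $w\in P$ with $ww^*=f_j$ and $w^*w=f_1$. As $w$ commutes with $f'_j$, we have $\tau(f_jf_j')=\tau(f_1f'_j)$. Summing over $j$ gives
\[\big|\tau\big(u(1-e_v)y\big)\big|\leq\|y\|\sum_j\tau(f_1f_j')\leq\|y\|\,\tau(f_1)\leq\|y\|/r.\]
Now let $r\to\infty$.
\end{proof}

Taking $y=q_{n,U}z$ we get the following.

\begin{corollary}\label{corollary:vanishing}
Let $U$ be an $n$-set and let $z\in M$ be central. If $g$ moves a vertex of $\Lv_n$ whose shadow lies outside $U$, then $\tau(\pi(g)q_{n,U}z)=0$.
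\end{corollary}

We also need to recognize the projections $q_{n,U}$ when $\chi$ is given by a formula.

\begin{lemma}\label{lemma:recognition}
Let $(K,\varphi)$ be a random pair consisting of a closed set and a positive definite function on $\Gamma$. Suppose that almost surely $\varphi$ vanishes outside $\Stab(K)$, and for every $n$ it equals $1$ on some $N_m(U_n(K))$. If $\chi=\E[\varphi]$, then
\[\tau\big(\pi(g)q_{n,U}\big)=\E\big[\varphi(g)\,\one\{U_n(K)=U\}\big].\]
\end{lemma}

\begin{proof}
The projections $p_{v,m}$, $e_v$ and $q_{n,U}$ make sense in any unitary representation. They are compatible with subrepresentations and direct integrals. Let $(\sigma,\xi)$ be the GNS representation and cyclic vector of $\varphi$. Then $\pi$ is the cyclic subrepresentation of the direct integral of the $\sigma$ generated by the field $\xi$. So it is enough to show that $e_v\xi=\xi$ if $\Sh(v)$ misses $K$, and $e_v\xi=0$ otherwise.

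In the first case $\xi$ is fixed by some $N_m(v)$. In the second case take $x\in K\cap\Sh(v)$ and fix $m$. By Lemma \ref{lemma:orbits} there are $h_1,h_2,\ldots\in N_m(v)$ such that the points $h_ix$ are distinct. Then $h_j^{-1}h_i\notin\Stab(K)$ for $i\neq j$, so the vectors $\sigma(h_i)\xi$ are orthonormal. Hence
\[\|p_{v,m}\xi\|^2=\langle\sigma(h_i)\xi,\,p_{v,m}\xi\rangle\to0\quad\text{as }i\to\infty.\qedhere\]
\end{proof}

\subsection{Proof of Theorem \ref{theorem:induced}}

Let $\chi$ be indecomposable, so that $M$ is a factor. The sum of the $q_{n,U}$ over a $\Gamma$-orbit of $n$-sets is a central projection, hence $0$ or $1$. So $U_n(K_\chi)$ is uniform on a single orbit for each $n$. Thus $K_\chi$ has the law of $\widetilde C$, where $C$ is a typical realization of $K_\chi$.

For a translate $K$ of $C$ put
\[\chi_{K,n}(g)=\frac{\tau\big(\pi(g)q_{n,U_n(K)}\big)}{\tau\big(q_{n,U_n(K)}\big)}.\]
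This function is positive definite, and $\chi_{hK,n}(hgh^{-1})=\chi_{K,n}(g)$. For fixed $g$ the sequence $\chi_{\widetilde C,n}(g)$ is a bounded martingale with mean $\chi(g)$. So for almost every $K$ the functions $\chi_{K,n}$ converge pointwise. The limits $\chi_K$ form an equivariant family of positive definite functions with $\chi=\E[\chi_{\widetilde C}]$.

If $g$ moves a point $x\in K$, then it moves $x|_n$ for all large $n$. So $\chi_K(g)=0$ by Corollary \ref{corollary:vanishing}. By equivariance $\chi_K$ is invariant under conjugation by $\Stab(K)$. It is therefore a character of $\Stab(K)$, extended by zero.

Fix $n$. For $m\geq n$ consider the projection
\[z_m=\sum_Uq_{n,U}\prod_{v\in\Lv_n,\ \Sh(v)\subseteq U}p_{v,m}.\]
It commutes with $\pi(\Gamma)$, so it is $0$ or $1$. It increases to $1$ as $m\to\infty$. Hence $z_{m_n}=1$ for some $m_n$, which means that
\begin{equation}\label{eqn:kernel}
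\pi(h)q_{n,U}=q_{n,U}\qquad\text{for every $n$-set $U$ and every }h\in N_{m_n}(U).
\end{equation}
So $\chi_{K,j}=1$ on $N_{m_n}(U_n(K))$ for all $j\geq n$, and the same holds for $\chi_K$. The elements at which a normalized positive definite function equals $1$ form a subgroup. Thus $\chi_K=1$ on $L'(K,(m_n))$.

Finally, Lemma \ref{lemma:recognition} applies to any family with the stated properties. It shows that $\chi$ determines the law of $\widetilde C$ and the conditional expectation of $\chi_{\widetilde C}$ given each $U_n(\widetilde C)$. These determine the law of the pair. \qed

\subsection{Proof of Theorem \ref{theorem:characters}}

Tameness enters only through the next lemma.

\begin{lemma}\label{lemma:truncation}
Let $\Gamma$ be tame, let $\chi$ be any character, and let $z\in M$ be a central projection. Then, with $U$ running over $n$-sets,
\[\tau\big(\pi(g)z\big)=\lim_{n\to\infty}\ \sum_{U\,:\,g\in\Rst(U)}\tau\big(\pi(g)q_{n,U}z\big).\]
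\end{lemma}

\begin{proof}
The sum over all $U$ equals the left hand side. By Corollary \ref{corollary:vanishing} only those $U$ contribute for which $g$ fixes every vertex of $\Lv_n$ outside $U$. Each term is at most $\tau(q_{n,U})$ in absolute value. So the error is at most
\[\P\big[g\text{ fixes }x|_n\text{ for all }x\in K_\chi\big]-\P\big[g\in\Rst(U_n(K_\chi))\big].\]
This tends to $\P[g\in\Stab(K_\chi)]-\P[g\in\Stab^0(K_\chi)]$, which is $0$ by (\ref{eqn:tame}).
\end{proof}

Let $\Gamma$ now be a tame branch group. If $U$ is an $n$-set, then
\[\Rst(\Lv_n)\leq\Rst(U)\times\Rst(\partial T\setminus U).\]
So $\Rst(\Lv_n)$ acts on $\Rst(U)$ by inner automorphisms. This shows that the orbits $\Or_n$ are finite.

\medskip\noindent\textbf{Every indecomposable character comes from a tower.}
Let $\chi$ be indecomposable. Let $Z_n$ be the direct sum, over the $n$-sets $U$, of the centers of the algebras $\pi(\Rst(U))''q_{n,U}$. The group $\Gamma$ acts on $Z_n$ by conjugation. Only the scalars are fixed, since $M$ is a factor, and the finite index subgroup $\Rst(\Lv_n)$ acts trivially. Hence $Z_n$ is finite dimensional, and $\Gamma$ permutes its minimal projections transitively.

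Let $z\leq q_{n,U}$ be a minimal projection of $Z_n$. Then $g\mapsto\pi(g)z$ is a factor representation of $\Rst(U)$. By (\ref{eqn:kernel}) it factors through $\Rst(U)/N_{m_n}(U)$, a subgroup of the virtually abelian group $\Gamma/N_{m_n}$. So it is a multiple of an irreducible finite dimensional representation $\rho_z$.

Choose minimal projections $z_n\in Z_n$ recursively so that $z_nz_{n+1}\neq0$, and let $z_n\leq q_{n,U_n}$. The sequence $(U_n)$ is consistent, so it comes from a closed set. Both $z_n$ and $z_{n+1}$ commute with $\pi(\Rst(U_n))$. So $z_nz_{n+1}$ is a nonzero intertwiner, and $\rho_{z_n}$ occurs in the restriction of $\rho_{z_{n+1}}$. We have obtained a tower. For this tower
\[\chi_n(g)=\sum_z\tau(z)\varphi_{\rho_z}(g)=\sum_{U\,:\,g\in\Rst(U)}\tau\big(\pi(g)q_{n,U}\big),\]
where $z$ runs over the minimal projections of $Z_n$. By Lemma \ref{lemma:truncation}, $\chi_n\to\chi$.

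\medskip\noindent\textbf{Every tower gives a character.}
Let $(C,(\rho_n))$ be a tower, and write $U_n=U_n(C)$ and $R_n=\Rst(U_n)$. For $j\geq n$ the group $R_j$ fixes $C$ pointwise. So it preserves $U_n$ and normalizes $R_n$. By Clifford's theorem, the restriction of $\varphi_{\rho_j}$ to $R_n$ is the average of the $R_j$-conjugates of $\varphi_{\rho_n}$. This set of conjugates increases with $j$ and has at most $|\Or_n|$ elements, so it stabilizes.

Hence $\varphi_{\rho_j}$ converges pointwise to a positive definite function $\varphi$ supported on $\Stab^0(C)$. The function $\varphi^{(n)}=\varphi\one_{R_n}$ is an average of conjugates of $\varphi_{\rho_n}$ by elements that preserve $U_n$. It has finitely many $\Gamma$-conjugates, so its conjugate $\gamma\cdot\varphi^{(n)}$ is defined for $\gamma\in\widehat\Gamma$. These conjugates converge, as $n\to\infty$, to a positive definite function $\gamma\cdot\varphi$. It is supported on $\Stab^0(\gamma C)$ and agrees with $\gamma\cdot\varphi^{(n)}$ on $\Rst(\gamma U_n)$.

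For Haar random $\gamma$ we have $\E[\gamma\cdot\varphi^{(n)}]=\chi_n$. So $\chi_n$ converges to the character $\chi=\E[\gamma\cdot\varphi]$.

\medskip\noindent\textbf{The character determines the orbits.}
By Lemma \ref{lemma:finite_dim} each $\rho_n$ is trivial on some $N_m(U_n)$. So Lemma \ref{lemma:recognition} applies to the pair $(\gamma C,\gamma\cdot\varphi)$. For an $n$-set $U$ and $g\in\Rst(U)$ it gives
\begin{equation}\label{eqn:recovery}
\tau\big(\pi(g)q_{n,U}\big)=\frac1{|\Or_n|}\sum_{\rho\,:\,(U,\rho)\in\Or_n}\varphi_\rho(g).
\end{equation}
Characters of inequivalent irreducible representations are linearly independent. Hence $\chi$ determines $\Or_n$. Conversely the orbits $\Or_n$ determine $\chi$ by definition.

\medskip\noindent\textbf{The character is indecomposable.}
By (\ref{eqn:recovery}) and the faithfulness of $\tau$, the algebra $\pi(\Rst(U))''q_{n,U}$ is the direct sum of the matrix algebras of the representations $\rho$ with $(U,\rho)\in\Or_n$. Let $z\in M$ be a central projection. The functional $x\mapsto\tau(xz)$ is tracial, so there are unique numbers $c(U,\rho)$ with
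\[\tau\big(\pi(g)q_{n,U}z\big)=\sum_{\rho\,:\,(U,\rho)\in\Or_n}c(U,\rho)\,\varphi_\rho(g)\qquad\text{for }g\in\Rst(U).\]
By uniqueness $c$ is $\Gamma$-invariant, hence constant on $\Or_n$. Putting $g=1$ and summing over $U$ shows that the constant is $\tau(z)/|\Or_n|$. Lemma \ref{lemma:truncation} now gives
\[\tau(\pi(g)z)=\lim_n\tau(z)\chi_n(g)=\tau(z)\chi(g).\]
So $\tau(xz)=\tau(x)\tau(z)$ for all $x\in M$. With $x=z$ we get $z\in\{0,1\}$. Thus $M$ is a factor. \qed

\section{Corollaries: approximation and stability}\label{section:corollaries}

The following proposition reduces approximation questions to proper quotients. Approximating an IRS through finite levels of its fixed point set is also the approach of \cite[Section 6]{Zheng}.

\begin{proposition}\label{proposition:approximation}
Let $\Gamma$ be a tame weakly branch group. Every IRS of $\Gamma$ is a weak limit of IRS's pulled back from quotients $\Gamma/N_k$. Every character of $\Gamma$ is a pointwise limit of characters pulled back from these quotients.
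\end{proposition}

\begin{proof}
As $N_k$ decreases with $k$, the pulled back objects form convex sets. By the Krein--Milman theorem it suffices to treat ergodic IRS's and indecomposable characters. For an $n$-set $U$ and $k\geq n$, the group $\Rst(U)N_k$ fixes all vertices of $\Lv_k$ outside $U$. So these groups decrease to $\Rst(U)$ as $k\to\infty$. Recall also that $\Rst(U)\cap N_k=N_k(U)$.

Let $H$ be an ergodic IRS. By (\ref{eqn:tame}) the IRS's $H_n$ increase to $H$ almost surely. By (\ref{eqn:containment}), for $k\geq m_n$ we have $H_nN_k\cap\Rst(U_n(\Fix(H)))=H_n$. So the IRS's $H_nN_k$ decrease to $H_n$ as $k\to\infty$. This proves the first statement.

Let $\chi$ be indecomposable. For an $n$-set $U$ put
\[\psi_{n,U}(g)=\one_{\Rst(U)}(g)\,\tau\big(\pi(g)q_{n,U}\big).\]
By Lemma \ref{lemma:truncation}, $\sum_U\psi_{n,U}\to\chi$ as $n\to\infty$. For $k\geq m_n$, (\ref{eqn:kernel}) shows that $\psi_{n,U}$ defines a positive definite function on
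\[\Rst(U)/N_k(U)\cong\Rst(U)N_k/N_k.\]
Extend it by zero to $\Gamma/N_k$, and let $\psi_{n,U,k}$ be the pullback to $\Gamma$. Conjugation permutes these functions as it permutes the sets $U$. So $\sum_U\psi_{n,U,k}$ is a character pulled back from $\Gamma/N_k$. It tends to $\sum_U\psi_{n,U}$ as $k\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:stability}]
By (S1), (S2) and (S3), both approximation properties hold in every $\Gamma/N_k$. By Proposition \ref{proposition:approximation} they hold in $\Gamma$. If $\Gamma$ is finitely generated and amenable, then (S1) and (S2) give both kinds of stability.

For a finitely generated branch group the quotients $\Gamma/N_k$ are finitely generated and virtually abelian. The Basilica group is a $2$-generated weakly branch group \cite{GZ}, and it is amenable \cite{BV}. It has bounded activity, so it is tame by Proposition \ref{proposition:tame}. All its proper quotients are virtually nilpotent \cite[Section 4]{Francoeur}.
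\end{proof}

\section{A branch group that is not tame}\label{section:example}

We prove Theorem \ref{theorem:counterexample}. The plan is to find two elements that are conjugate in every finite quotient, and to tell them apart by their germs on a random closed set.

\subsection{The group}

Let $T$ be the tree of words over $X=\{0,1,2,3,4\}$, and let $A$ be the alternating group on $X$. Suppose that $W$ is a set of words, none of which is a proper prefix of another. For $a\in A$ let $a_W$ be the automorphism with vertex permutation $a$ at every $w\in W$, and trivial vertex permutations elsewhere. It changes at most one letter of each ray. The elements $a_W$ form a copy $A_W$ of $A$. Put
\[P=\{4^n3\mid n\geq0\},\qquad B=\langle A_{\{\emptyset\}},A_P\rangle.\]

Fix positive integers $\ell_1,\ell_2,\ldots$, to be chosen in the Appendix. Cut the set of positions $\{1,2,\ldots\}$ into consecutive intervals $I_1,J_1,I_2,J_2,\ldots$ with $|I_k|=\ell_k$ and $|J_k|=k$. Let $n_k$ be the last position of $J_k$, and let $I=\bigcup_kI_k$. For $i\in\{0,1\}$ put $Z^i_0=\{\emptyset\}$ and
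\[Z^i_k=\big\{i^{\ell_1}u_1\cdots i^{\ell_k}u_k\ \big|\ u_j\in X^j\setminus\{0^j\}\big\},\qquad W^i=\bigcup_{k\geq1}Z^i_{k-1}\,i^{\ell_k}\,0^k.\]
So a word of $W^i$ has the letter $i$ on its positions in $I$, and it ends with the first block $J_k$ that consists of zeros. Our group is
\[\Gamma=\langle B,A_{W^0},A_{W^1}\rangle.\]

Let $W^i_k$ be the finite set of words in $W^i$ of length at most $n_k$. Then
\[W^i=W^i_k\sqcup Z^i_kE^i_k\]
for a set of words $E_k^i$, all of which begin with $i^{\ell_{k+1}}$.

The next proof uses a commutator argument going back to Neumann \cite{Neumann}.

\begin{lemma}\label{lemma:example_branch}
The group $\Gamma$ contains $\Alt_f(T)$, and for every $k\geq1$ the stabilizer of the level $\Lv_{n_k}$ equals $N_{n_k}$. Consequently $\Gamma$ is a just-infinite branch group, and each of its finite dimensional representations is trivial on a level stabilizer.
\end{lemma}

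\begin{proof}
The element $a_P$ fixes $\Lv_1$. Its sections there are $a_{\{\emptyset\}}$ at $3$, $a_P$ at $4$, and trivial elsewhere. Conjugate $b_P$ by the permutation $(1\,2\,3)$ at the root, and take the commutator with $a_P$. The result is $[a,b]_{4P}$. Using $(1\,2\,4)$ instead gives $[a,b]_{\{3\}}$. As $A$ is perfect and transitive, $B$ contains the copy of $B$ acting below each vertex of $\Lv_1$. By induction it contains the copy below every vertex. In particular $\Alt_f(T)\leq B$.

Fix $k$ and $i$, and drop the index $i$. Since $A_{W_k}\leq B$, we have $A_{Z_kE_k}\leq\Gamma$. Pick $v\in Z_k$ and $c\in A$ with $c(i)\neq i$, and let $f=c_{Z_k\setminus\{v\}}\in B$. Below the vertices of $Z_k\setminus\{v\}$, the elements $a_{Z_kE_k}$ and $fb_{Z_kE_k}f^{-1}$ have disjoint supports. So their commutator is $[a,b]_{vE_k}$. Thus $A_{vE_k}\leq\Gamma$. Conjugating by $\Alt_f(T)$ gives the same for every $v\in\Lv_{n_k}$.

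So $\Gamma$ contains the copy of the perfect group $G_k=\langle B,A_{E_k^0},A_{E_k^1}\rangle$ below each vertex of $\Lv_{n_k}$. All sections of the generators of $\Gamma$ on this level lie in $G_k$. Hence the level stabilizer is the direct product of these copies, and it equals both $\Rst(\Lv_{n_k})$ and $N_{n_k}$.

It follows that all $\Rst(\Lv_m)$ and all $N_m$ have finite index, so $\Gamma$ is branch and just-infinite. The last claim follows from Lemma \ref{lemma:finite_dim} applied to the root.
\end{proof}

Let $a=(0\,1\,2\,3\,4)$, $s=a_{W^0}$ and $t=a_{W^1}$. Let $\sigma\in\Alt(T)$ apply $a$ to every letter in a position of $I$. It maps $W^0$ to $W^1$, and $\sigma s\sigma^{-1}=t$. As $\overline\Gamma=\Alt(T)$, the elements $s$ and $t$ are conjugate in $\Gamma$ modulo every level stabilizer. By Lemma \ref{lemma:example_branch},
\begin{equation}\label{eqn:obstruction}
\varphi_\rho(s)=\varphi_\rho(t)\quad\text{for every finite dimensional representation $\rho$ of $\Gamma$.}
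\end{equation}

\subsection{The IRS}

Let $Y$ be the set of rays that have the letter $0$ in all but finitely many positions of $I$. It is $\sigma$-compact and $\Gamma$-invariant. For a closed set $K$ define
\[H(K)=\{g\in\Stab(K)\mid g\text{ fixes a neighborhood of each point of }K\cap Y\}.\]
This is a subgroup, and it depends equivariantly on $K$. The dependence is Borel, because $g\in H(K)$ says that $K$ misses the $\sigma$-compact set $(\partial T\setminus\Fix(g))\cup(Y\cap\partial\Fix(g))$. Let $C$ be the set of rays with the letter $0$ in every position outside $I$. Then $H=H(\widetilde C)$ is an ergodic IRS.

A Haar random element of $\Alt(T)$ has independent uniform vertex permutations. So the tree of prefixes of $\widetilde C$ branches fully at the positions in $I$. At the other positions each of its vertices has a single child, chosen uniformly and independently. Hence $\widetilde C$ contains exactly one ray $\xi^i$ with the letter $i$ throughout $I$. The remaining letters of $\xi^i$ are independent and uniform.

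The set $\Fix(a_{W^i})$ consists of the rays with no prefix in $W^i$. If a word of $W^i$ is a prefix of a ray in $\widetilde C$, then it is a prefix of $\xi^i$. So $\widetilde C\subseteq\Fix(a_{W^i})$ if and only if no block $J_k$ of $\xi^i$ consists of zeros. This has probability
\[\theta=\prod_{k\geq1}\big(1-5^{-k}\big)>0.\]

The set $\partial\Fix(a_{W^i})$ consists of the rays that have a prefix in $Z_k^i$ for every $k$. Whenever $s$ fixes $\widetilde C$ pointwise, we therefore have $\xi^0\in Y\cap\partial\Fix(s)$. This shows that $\Gamma$ is not tame and that $\P[s\in H]=0$. On the other hand $\partial\Fix(t)$ misses $Y$, so $\P[t\in H]=\theta$.

By (\ref{eqn:obstruction}), the character $g\mapsto\P[g\in H]$ is not a limit of normalized characters of finite dimensional representations. For an IRS supported on finite index subgroups, the corresponding character is a convex combination of normalized permutation characters. So it takes the same value at $s$ and $t$, and $H$ is not co-sofic.

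By Lemma \ref{lemma:amenable} below, the $\ell_k$ can be chosen so that $\Gamma$ is amenable. Then (S1) and (S2) complete the proof of Theorem \ref{theorem:counterexample}. \qed

\section{Appendix}\label{section:appendix}

We compare $\Gamma$ with permutational wreath products. Limits of this kind in the space of marked groups also appear in \cite{BE,KP}.

\begin{lemma}\label{lemma:amenable}
For a suitable sequence $(\ell_k)$, the group $\Gamma$ of Section \ref{section:example} is amenable.
\end{lemma}

\begin{proof}
Let $S$ be the disjoint union of $A_{\{\emptyset\}}$, $A_P$, $A_{W^0}$ and $A_{W^1}$, viewed as a symmetric set of formal generators. For a group $G$ generated by $S$, let $p_r(G)$ be the proportion of words of even length $r$ that are trivial in $G$. By Kesten's theorem \cite{Kesten}, $G$ is amenable if and only if $\sup_rp_r(G)^{1/r}=1$. The group $B$ consists of finite-state automorphisms of bounded activity, so it is amenable by \cite{BKN}.

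Suppose that $\ell_1,\dots,\ell_k$ have been chosen. To each $s\in S$ we attach an element $\bar s\in B$ and a finitely supported function $f_s:\partial T\to A$.
\begin{itemize}
\item If $s$ lies in $A_{\{\emptyset\}}$ or $A_P$, then $\bar s=s$ and $f_s=1$.
\item If $s=a_{W^i}$, then $\bar s=a_{W^i_k}$, and $f_s$ equals $a$ on $Z^i_ki^\infty$ and $1$ elsewhere.
\end{itemize}
Let $\Lambda_k$ be the group generated by the permutations $(x,c)\mapsto(\bar sx,f_s(x)c)$ of $\partial T\times A$. It depends only on $\ell_1,\dots,\ell_k$. It maps onto $B$ with locally finite kernel, so it is amenable. Choose an even $r$ with $p_r(\Lambda_k)^{1/r}\geq1-1/k$.

Let $\Omega_i$ be the finite set of rays obtained from $Z_k^ii^\infty$ by applying at most $r$ of the elements $\bar s$. All these rays end in $i^\infty$. Choose $\ell_{k+1}$ so large that, for $n=n_k+\ell_{k+1}$ and $i=0,1$, every ray in $\Omega_i$ has the letter $i$ in all positions from $n$ on.

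We claim that every word $\omega=s_r\cdots s_1$ that is trivial in $\Lambda_k$ is trivial in $\Gamma$, whatever the later $\ell_j$ are. This gives $p_r(\Gamma)^{1/r}\geq1-1/k$. Starting from $\ell_1=1$ and repeating the step for all $k$ then proves the lemma.

Call the vertices in $Z_k^ii^{\ell_{k+1}}\subseteq\Lv_n$ \emph{special of type $i$}, and write $E^i_k=i^{\ell_{k+1}}F^i$. The elements $s$ and $\bar s$ act in the same way on $\Lv_n$. They have the same sections on this level, except that $a_{W^i}$ has the section $a_{F^i}$ at the special vertices of type $i$. All sections of $a_{W_k^i}$ on $\Lv_n$ are trivial.

Since $\bar s_r\cdots\bar s_1=1$, the word $\omega$ fixes $\Lv_n$. Let $v_0\in\Lv_n$ and $v_j=\bar s_jv_{j-1}$. The section of $\omega$ at $v_0$ is
\[s_r|_{v_{r-1}}\cdots s_1|_{v_0}.\]
If no $v_j$ is special, this is also the section of $\bar s_r\cdots\bar s_1$, so it is trivial.

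Suppose that some $v_j$ is special of type $i$. Put $x_j=v_ji^\infty$, and define $x_0,\dots,x_r$ by the relations $x_p=\bar s_px_{p-1}$. All $x_p$ lie in $\Omega_i$. So $x_p=v_pi^\infty$, and $v_p$ ends with the letter $i$.

At such a vertex the elements of $A_{\{\emptyset\}}$, $A_P$ and $A_{W^{1-i}}$ have trivial sections. Moreover $v_p$ is special of type $i$ exactly when $x_p\in Z^i_ki^\infty$. Hence $s|_{v_p}=\big(f_s(x_p)\big)_{F^i}$ for all $s\in S$. The section of $\omega$ at $v_0$ is therefore $b_{F^i}$, where
\[b=f_{s_r}(x_{r-1})\cdots f_{s_1}(x_0).\]
In $\Lambda_k$ the word $\omega$ sends $(x_0,1)$ to $(x_0,b)$. So $b=1$, and the claim follows.
\end{proof}

\begin{thebibliography}{BKN10}

\bibitem[Ab06]{Abert} M.~Ab\'ert, Representing graphs by the non-commuting relation, \emph{Publ. Math. Debrecen} 69 (2006).

\bibitem[AGV14]{AGV} M.~Ab\'ert, Y.~Glasner and B.~Vir\'ag, Kesten's theorem for invariant random subgroups, \emph{Duke Math. J.} 163 (2014).

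\bibitem[BE15]{BE} L.~Bartholdi and A.~Erschler, Ordering the space of finitely generated groups, \emph{Ann. Inst. Fourier} 65 (2015).

\bibitem[BKN10]{BKN} L.~Bartholdi, V.~Kaimanovich and V.~Nekrashevych, On amenability of automata groups, \emph{Duke Math. J.} 154 (2010).

\bibitem[BV05]{BV} L.~Bartholdi and B.~Vir\'ag, Amenability via random walks, \emph{Duke Math. J.} 130 (2005).

\bibitem[BLT19]{BLT} O.~Becker, A.~Lubotzky and A.~Thom, Stability and invariant random subgroups, \emph{Duke Math. J.} 168 (2019).

\bibitem[BT18]{BT} F.~Bencs and L.~M.~T\'oth, Invariant random subgroups of groups acting on rooted trees, arXiv:1801.05801.

\bibitem[DG23]{DG} A.~Dudko and R.~Grigorchuk, Characters and IRS's on branch groups and embeddings into hyperfinite factor, arXiv:2312.13124.

\bibitem[DM26]{DM} A.~Dudko and C.~Medynets, Characters and $II_1$-factor representations of full groups of Cantor minimal systems, arXiv:2602.16885.

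\bibitem[Ec25]{Eckhardt} C.~Eckhardt, Residually finite amenable groups that are not Hilbert--Schmidt stable, arXiv:2501.07791.

\bibitem[Fr20]{Francoeur} D.~Francoeur, On maximal subgroups of infinite index in branch and weakly branch groups, \emph{J. Algebra} 560 (2020).

\bibitem[Gr00]{Grigorchuk} R.~Grigorchuk, Just infinite branch groups, in \emph{New Horizons in pro-$p$ Groups}, Birkh\"auser, 2000.

\bibitem[G\.Z02]{GZ} R.~Grigorchuk and A.~\.Zuk, On a torsion-free weakly branch group defined by a three state automaton, \emph{Internat. J. Algebra Comput.} 12 (2002).

\bibitem[HS18]{HS} D.~Hadwin and T.~Shulman, Stability of group relations under small Hilbert--Schmidt perturbations, \emph{J. Funct. Anal.} 275 (2018).

\bibitem[KP13]{KP} M.~Kassabov and I.~Pak, Groups of oscillating intermediate growth, \emph{Ann. of Math.} 177 (2013).

\bibitem[Ke59]{Kesten} H.~Kesten, Full Banach mean values on countable groups, \emph{Math. Scand.} 7 (1959).

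\bibitem[LV24]{LV} A.~Levit and I.~Vigdorovich, Characters of solvable groups, Hilbert--Schmidt stability and dense periodic measures, \emph{Math. Ann.} 389 (2024).

\bibitem[Ne86]{Neumann} P.~M.~Neumann, Some questions of Edjvet and Pride about infinite groups, \emph{Illinois J. Math.} 30 (1986).

\bibitem[Ta79]{Takesaki} M.~Takesaki, \emph{Theory of Operator Algebras I}, Springer, 1979.

\bibitem[Th64]{Thoma} E.~Thoma, Die unzerlegbaren, positiv-definiten Klassenfunktionen der abz\"ahlbar unendlichen, symmetrischen Gruppe, \emph{Math. Z.} 85 (1964).

\bibitem[Ve12]{Vershik} A.~Vershik, Totally nonfree actions and the infinite symmetric group, \emph{Mosc. Math. J.} 12 (2012).

\bibitem[Zh19]{Zheng} T.~Zheng, On rigid stabilizers and invariant random subgroups of groups of homeomorphisms, arXiv:1901.04428.

\end{thebibliography}

\end{document}
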